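\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Leb}{\mathrm{Leb}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\vm}{\boldsymbol m}
\newcommand{\vx}{\boldsymbol x}
\newcommand{\vv}{\boldsymbol v}
\newcommand{\vp}{\boldsymbol p}
\newcommand{\vo}{\boldsymbol 0}
\newcommand{\trans}{\,{}^{\mathrm t}}
\newcommand{\ee}{\mathrm e}
\newcommand{\ii}{\mathrm i}
\newcommand{\dd}{\,\mathrm d}
\renewcommand{\labelenumi}{\textup{(\roman{enumi})}}

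\title{Square-root cancellation for Siegel theta sums\\ with algebraic coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
Let $Q$ be a quadratic form in $n$ variables whose coefficients are algebraic and satisfy no relation of low degree. We prove that the theta sums of the forms $tQ$ have square-root cancellation in $L^\beta(\mathrm dt)$ for some $\beta>2$, uniformly on all dyadic ranges of $t$ outside the major arc at zero. It follows that the number of lattice points in the ellipsoid $Q\le r^2$ differs from its volume by $O(r^{n/2}\log r)$. This is the exponent that Jarn\'ik obtained for almost every diagonal form. In mean square the remainder has the optimal order $r^{(n-1)/2}$, and on this scale it has a limit law. For indefinite forms we obtain a quantitative Oppenheim theorem with a square-root error term. The proof uses a Casimir operator to deform the integer lattice in a large representation of the symplectic group. The deformed lattice is controlled by the subspace theorem and a Margulis function.
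\end{abstract}

\tableofcontents

\section{Introduction}

Let $X\in\Sym_n(\R)$ be an invertible symmetric matrix, and put $Q(\vv)=\vv X\trans\vv$ for row vectors $\vv\in\R^n$. This paper concerns the sums
\begin{equation}\label{eq:S}
S_f(M,tX,\vx)=\sum_{\vm\in\Z^n}f\big(M^{-1}(\vm+\vx)\big)\,e\big(\tfrac12tQ(\vm+\vx)\big),
\end{equation}
where $f$ belongs to the Schwartz class $\mathcal S(\R^n)$, $M\ge1$, $\vx\in\R^n$ and $e(u)=\ee^{2\pi\ii u}$. The matrix $X$ is fixed, and we average over the real variable $t$ only. Such averages govern the distribution of the values of $Q$. For positive definite $X$ they govern in particular the lattice remainder
\begin{equation}
E_X(r,\vx)=\#\{\vm\in\Z^n:Q(\vm+\vx)\le r^2\}-r^n\operatorname{vol}\{Q\le1\}.
\end{equation}

Griffin, Marklof and Osman \cite[Theorem 1.3]{GMO} showed that $M^{-n/2}|S_f(M,tX,\vo)|$ has a limit law for random $t$. If the entries $x_{ij}$, $i\le j$, are linearly independent over $\Q$, the law is the same as for a random quadratic form. For fixed $X$ this is convergence in distribution only, whereas counting problems require moments.

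For $n=2$, control of the second moment is the escape of mass problem solved by Eskin, Margulis and Mozes \cite{EMM2}. Kim, Marklof and Welsh \cite{KMW} recently bounded a moment of order above two for Diophantine diagonal forms with $n=3$, averaged over long ranges of $t$. In general the method of \cite{EMM1,BGHM} bounds only the moments of order below $4/n$. For $n\ge4$ it therefore misses even the first moment.

The known counting results reflect this. Bentkus and G\"otze \cite{BG} and G\"otze \cite{Go} proved that $E_X=o(r^{n-2})$ for irrational $X$, for $n\ge9$ and $n\ge5$ respectively. For Diophantine forms of any signature, Buterus, G\"otze, Hille and Margulis \cite{BGHM} save a bounded power of $r$. Much smaller errors are known for random forms. Jarn\'ik \cite{Ja} proved that $E_X(r,\vo)=O(r^{n/2+\varepsilon})$ for almost every diagonal $X$; see also \cite{AM,Ke}.

We will prove bounds of this strength for explicit forms in every dimension. Call $X$ \emph{generic algebraic} if its entries are algebraic and no nonzero homogeneous rational polynomial of degree at most $D_n$ vanishes at $(x_{ij})_{i\le j}$. Here $D_n\ge n$ is a computable constant, fixed in Section \ref{sec:dioph}. A positive definite example is
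\begin{equation}
x_{ij}=2n\delta_{ij}+2^{1/p_{ij}}\qquad(i\le j),
\end{equation}
where the $p_{ij}$ are distinct primes larger than $D_n$. If $X$ is generic algebraic, then $\det X\ne0$. Moreover, the entries of $X$ with $i\le j$ are linearly independent over $\Q$, and so are those of $X^{-1}$.

\begin{theorem}\label{thm:1}
Let $n\ge2$, let $X$ be generic algebraic, and let $f\in\mathcal S(\R^n)$ and $0<\beta<2.02$.
\begin{enumerate}
\item \emph{Uniform bound.} Fix $c>0$. For all $M\ge1$, $\tau\ge c/M$ and $\vx\in\R^n$,
\begin{equation}\label{eq:main}
\frac1\tau\int_{\tau\le|t|\le2\tau}|S_f(M,tX,\vx)|^\beta\dd t\ll_{X,f,\beta,c}M^{n\beta/2}.
\end{equation}
\item \emph{Moments.} Let $\lambda$ be a probability measure with bounded density and compact support in $\R\setminus\{0\}$. With $\Psi_f$ the tail function of \cite[Theorem 1.1]{GMO},
\begin{equation}
\lim_{M\to\infty}\int\big(M^{-n/2}|S_f(M,tX,\vo)|\big)^\beta\dd\lambda(t)=\beta\int_0^\infty R^{\beta-1}\Psi_f(R)\dd R.
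\end{equation}
For $\beta=2$ and even $f$ the limit is $2\|f\|_2^2$.
\end{enumerate}
\end{theorem}

The principal application is to ellipsoids. Write $|\vp|_*=(\vp X^{-1}\trans\vp)^{1/2}$.

\begin{theorem}\label{thm:2}
Let $n\ge3$, let $X$ be positive definite and generic algebraic, and let $\vx\in\R^n$.
\begin{enumerate}
\item \emph{Pointwise bound.} For $r\ge2$, uniformly in $\vx$,
\begin{equation}
E_X(r,\vx)=O_X(r^{n/2}\log r).
\end{equation}
\item \emph{Mean square.} We have
\begin{equation}\label{eq:variance}
\lim_{M\to\infty}\frac1M\int_1^M\frac{E_X(r,\vx)^2}{r^{n-1}}\dd r=\frac1{\pi^2\det X}\sum_{\vp\in\Z^n\setminus\{\vo\}}\frac{\cos^2(2\pi\vp\trans\vx)}{|\vp|_*^{n+1}}.
\end{equation}
\item \emph{Limit law.} If $r$ is uniformly distributed in $[1,M]$, then $r^{-(n-1)/2}E_X(r,\vx)$ converges in distribution as $M\to\infty$.
\end{enumerate}
\end{theorem}

In the plane, statements such as (ii) and (iii) are due to Heath-Brown \cite{HB} and Bleher \cite{Bl}. In higher dimension they were proved for round balls with Diophantine centre by Bleher and Bourgain \cite{BB}. Here the cancellation comes from the form, and the centre is arbitrary.

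The last theorem holds in any signature.

\begin{theorem}\label{thm:3}
Let $n\ge3$, let $X$ be generic algebraic, and let $f\in C_c^\infty(\R^n)$. Uniformly for $M\ge2$, $\vx\in\R^n$ and all intervals $I\subset\R$,
\begin{equation}
\sum_{\substack{\vm\in\Z^n\\Q(\vm+\vx)\in I}}f\big(M^{-1}(\vm+\vx)\big)=\int_{Q(\vv)\in I}f(M^{-1}\vv)\dd\vv+O_{X,f}(M^{n/2}\log M).
\end{equation}
\end{theorem}

\begin{remark}
Let $n\ge5$. For indefinite $Q$, Theorem \ref{thm:3} gives the asymptotics of the quantitative Oppenheim theorem \cite{EMM1} in intervals as short as $M^{2-n/2+\varepsilon}$. For definite $Q$, Theorem \ref{thm:2} (i) shows that consecutive values of $Q$ near $\xi$ are $O(\xi^{1-n/4}\log\xi)$ apart.
\end{remark}

\begin{remark}
One expects the pointwise bound $O(r^{(n-1)/2+\varepsilon})$, which we do not prove. The bound $2.02$ has not been optimised; the limit law has moments of every order below $2(n+1)$. The implied constants come from the subspace theorem and are ineffective.
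\end{remark}

The idea of the proof is the following. A large value of \eqref{eq:S} gives a short integer vector in $\wedge^n\R^{2n}$ along an orbit of $\SL(2,\R)$. The usual barrier $4/n$ arises because this representation has highest weight $n$. In its $k$th tensor power, however, most irreducible summands have highest weight $O(k)$ rather than $nk$. We shrink each summand according to its highest weight, and obtain a new lattice in which the vector stays short on a large hyperbolic ball. The subspace theorem shows that the new lattice is not too degenerate at the start of the orbit. A non-divergence estimate then shows that such balls are rare.

Two ingredients are borrowed. The use of filtrations on large tensor powers in Diophantine approximation goes back to Faltings and W\"ustholz \cite{FW}; see also \cite{RV}, and \cite{BS} for the dynamical point of view. Our Margulis function is a version of the one constructed by Benoist and Quint \cite{BQ}, who build on \cite{EMM1}.

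Section \ref{sec:dioph} proves the Diophantine inequality and Section \ref{sec:nondiv} the non-divergence estimate. Section \ref{sec:tail} combines them into a tail bound for the height. Theorem \ref{thm:1} is deduced in Section \ref{sec:moments}, and Theorems \ref{thm:2} and \ref{thm:3} in Section \ref{sec:lattice}.

\section{Heights and a Diophantine inequality}\label{sec:dioph}

From now on $X$ is generic algebraic, and implied constants may depend on it. Matrices act on the right. As in \cite[Section 4]{GMO}, the group $\SL(2,\R)$ acts on $\R^{2n}$ through the embedding $\varphi_X$ into $\Sp(n,\R)$. We set
\[
\varphi_X\begin{pmatrix}a&b\\c&d\end{pmatrix}=\begin{pmatrix}aI&bX\\cX^{-1}&dI\end{pmatrix},\qquad
g_z=\begin{pmatrix}1&t\\0&1\end{pmatrix}\begin{pmatrix}y^{1/2}&0\\0&y^{-1/2}\end{pmatrix}\quad(z=t+\ii y).
\]
Let $H(g)=\max_{\gamma\in\Sp(n,\Z)}\det Y(\gamma g)^{1/4}$, where $Y(g)$ is the imaginary part of $g\cdot\ii I$, and put $\alpha_X(z)=H(\varphi_X(g_z))^2$. Marklof and Welsh \cite[Corollary 4.5]{MW} proved that the theta function of $f$ is $O_f(H)$, uniformly in the Heisenberg variable. Thus
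\begin{equation}\label{eq:theta}
|S_f(M,tX,\vx)|^2\ll_f M^n\alpha_X(t+\ii M^{-2}).
\end{equation}
The number $\det Y(g)^{-1/2}$ is the norm of the exterior product of the last $n$ rows of $g$. Hence $H(gg')\asymp H(g)$ for $g'$ in a compact set, and
\begin{equation}\label{eq:L}
\alpha_X(z)^{-1}=\|Lg_z\|\quad\text{for some nonzero }L\in\wedge^n\Z^{2n}.
\end{equation}

Let $U_j$ be the $j$th symmetric power of the standard representation of $\SL(2,\R)$. We identify it with the dual of the space of polynomials $P(s)$ of degree at most $j$, by letting $(c,d)^j$ correspond to $P\mapsto c^jP(-d/c)$. Then
\begin{equation}\label{eq:action}
(ug_z)(s^r)=y^{j/2-r}\,u\big((s-t)^r\big)\qquad(u\in U_j,\ 0\le r\le j).
\end{equation}

Fix a multiple $k>n(n+1)$ of $(2n)!$, large enough in terms of $n$ for Lemma \ref{lem:window} and at least $1000$. Put
\[
V=(\wedge^n\R^{2n})^{\otimes k},\qquad V_\Z=(\wedge^n\Z^{2n})^{\otimes k},\qquad D_n=n(\dim V)^2.
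\]
Let $V_h$ be the subspace of \emph{weight} $h$, on which $g_{\ii y}$ acts by $y^{-h/2}$. It is spanned by standard basis vectors. Fix an isomorphism of representations, defined over the number field generated by $X$,
\[
V\simeq\bigoplus_\sigma U_{j_\sigma},\qquad v\mapsto(v_\sigma),\qquad 0\le j_\sigma\le nk.
\]
The linear forms $v_{\sigma,m}=v_\sigma(s^m)$, $0\le m\le j_\sigma$, are coordinates on $V$ with algebraic coefficients. The coordinate $v_{\sigma,m}$ depends only on the component of $v$ of weight $2m-j_\sigma$. Set
\begin{equation}\label{eq:omega}
\omega_{\sigma,m}=j_\sigma(j_\sigma+2)-(2m-j_\sigma)^2\ge4m(j_\sigma-m).
\end{equation}
These numbers can be as large as $n^2k^2$. The next proposition says that, for integer vectors, the relevant size is at most $2k^2$.

\begin{prop}\label{prop:dioph}
Uniformly for $\eta\ge0$ and nonzero $v\in V_\Z$,
\begin{equation}\label{eq:dioph}
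\max_{\sigma,m}\ |v_{\sigma,m}|\,\ee^{\eta(2k^2-\omega_{\sigma,m})}\gg1.
\end{equation}
\end{prop}

\begin{lemma}\label{lem:generic}
Let $W\subset V$ be a rational subspace of dimension $p\ge1$. There are $p$ coordinates $v_{\sigma,m}$, linearly independent on $W$, for which the mean of the numbers $\omega_{\sigma,m}$ is at most
\[
\bar\omega:=\frac{2n}{n+1}k(k+n+1)<2k^2.
\]
\end{lemma}

\begin{proof}
Let $\mathfrak n_+(B)$, $\mathfrak n_-(B)$ and $\mathfrak a(T)$ be the operators on $V\otimes\C$ induced by the Lie algebra elements
$\left(\begin{smallmatrix}0&B\\0&0\end{smallmatrix}\right)$, $\left(\begin{smallmatrix}0&0\\B&0\end{smallmatrix}\right)$ and $\left(\begin{smallmatrix}T&0\\0&-\trans T\end{smallmatrix}\right)$.
For invertible $Z\in\Sym_n(\C)$ put
\[
\Omega_Z=2\big(\mathfrak n_+(Z)\mathfrak n_-(Z^{-1})+\mathfrak n_-(Z^{-1})\mathfrak n_+(Z)\big).
\]
The operator $\Omega_X+\mathfrak a(I)^2$ is the Casimir operator of $\SL(2,\R)$. Hence $\Omega_X$ is diagonal in our coordinates, with entries $\omega_{\sigma,m}$. All the $\Omega_Z$ are conjugate, because all such $Z$ are congruent.

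Let $\Pi_\omega(Z)$ be the spectral projection of $\Omega_Z$ to $[0,\omega]$. It is a fixed rational polynomial in $\Omega_Z$, of degree less than $\dim V$. After multiplication by $(\det Z)^{(\dim V)^2}$, each minor of $\Pi_\omega(Z)|_W$ in rational bases is a homogeneous rational polynomial in $Z$ of degree $D_n$. Therefore the rank $p_\omega$ of $\Pi_\omega(X)|_W$ is at least the rank of $\Pi_\omega(Z)|_W$ for every $Z$.

Now take $Z=u\trans u$ with $u\in\mathrm U(n)$. Then $Z^{-1}=\overline Z$ and $\Omega_Z$ is Hermitian. The representation of $\mathrm U(n)$ on $\Sym_n(\C)$ is irreducible of dimension $n(n+1)/2$, and $\tr(Z\overline Z)=n$. Schur orthogonality gives
\[
\int_{\mathrm U(n)}\Omega_{u\trans u}\dd u=\frac2{n+1}\,\Omega,\qquad
\Omega=2\sum_B\big(\mathfrak n_+(B)\mathfrak n_-(B)+\mathfrak n_-(B)\mathfrak n_+(B)\big),
\]
where $B$ runs over a basis of $\Sym_n(\R)$ that is orthonormal for the trace form.

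Adding to $\Omega$ the positive semidefinite operator $\sum_{i,j}\mathfrak a(E_{ij})\mathfrak a(E_{ji})$, where the $E_{ij}$ are the matrix units, gives the Casimir operator of $\mathfrak{sp}(n)$ for the form $\frac12\tr$. On the representation of highest weight $(\mu_1,\dots,\mu_n)$ this operator equals $\sum_i\mu_i(\mu_i+2n+2-2i)$. All weights of $V$ satisfy $|\mu_i|\le k$, so $\Omega\le nk(k+n+1)$. Consequently some $Z=u\trans u$ satisfies $\tr(P_W\Omega_Z)\le p\bar\omega$, where $P_W$ is the orthogonal projection to $W$.

Select coordinates that are independent on $W$ greedily, in increasing order of $\omega_{\sigma,m}$. Exactly $p_\omega$ of the selected coordinates have $\omega_{\sigma,m}\le\omega$. Also $p_\omega\ge\tr(P_W\Pi_\omega(Z))$, since the rank of a product of two orthogonal projections is at least its trace. The sum of the selected $\omega_{\sigma,m}$ is therefore
\[
\int_0^\infty(p-p_\omega)\dd\omega\le\int_0^\infty\tr\big(P_W(1-\Pi_\omega(Z))\big)\dd\omega=\tr(P_W\Omega_Z)\le p\bar\omega.\qedhere
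\]
\end{proof}

We recall Schmidt's subspace theorem \cite[Chapter VI]{Sch}. Let $\ell_1,\dots,\ell_p$ be independent linear forms on $\R^p$ with algebraic coefficients, and let $\delta>0$. Then the nonzero $v\in\Z^p$ with $|\ell_1(v)\cdots\ell_p(v)|\ll\|v\|^{-\delta}$ lie, apart from finitely many, in finitely many proper rational subspaces.

\begin{proof}[Proof of Proposition \ref{prop:dioph}]
Suppose that the left side of \eqref{eq:dioph} tends to zero along a sequence $(v_i,\eta_i)$. Then $\eta_i\to\infty$ and $\log\|v_i\|\ll\eta_i$. Let $W$ be a rational subspace of least dimension that contains $v_i$ for infinitely many $i$. The product at $v_i$ of the coordinates given by Lemma \ref{lem:generic} is $O(\ee^{-(2k^2-\bar\omega)\eta_i})$. If $\dim W=1$ this is impossible, because a nonzero linear form is bounded below on the nonzero integer points of a line. If $\dim W>1$, the subspace theorem contradicts the minimality of $W$.
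\end{proof}

\section{Non-divergence on hyperbolic balls}\label{sec:nondiv}

In this section $U$ is an orthogonal sum of representations $U_j$, each with the inner product induced from $(\R^2)^{\otimes j}$, and $N=\dim U$. Let $\Delta\subset U$ be a lattice of any covolume. Constants may depend on $U$ but not on $\Delta$. A subspace is \emph{rational} if it is spanned by vectors of $\Delta$.

For $w\in\wedge^pU$ put $\|w\|_z=\|wg_z\|$. For rational $W$ let $\|W\|_z$ be the covolume of $(\Delta\cap W)g_z$, with $\|\{0\}\|_z=1$. Let $\mathcal B(z,r)$ be the closed ball in the upper half-plane of curvature $-1$, and define
\[
\psi_{z,r}(W)=\max_{z'\in\mathcal B(z,r)}\log\|W\|_{z'},\qquad z_0=1+\ii.
\]
The exponents in the following estimate do not depend on the representation.

\begin{prop}\label{prop:nondiv}
For $0<\varepsilon<\frac14$ there is $c=c(U,\varepsilon)>0$ with the following property. Let $\rho\ge0$ and $0\le r_0\le T$. Suppose that $\psi_{z_0,r_0}(W)\ge0$ for every rational $W$. Let $\mathcal A$ be the set of $t\in[1,2]$ for which some nonzero $u\in\Delta$ satisfies $\|u\|_z\le c$ for all $z\in\mathcal B(t+\ii\ee^{-T},\rho)$. Then
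\begin{equation}
\Leb(\mathcal A)\ll_{U,\varepsilon}\ee^{-(1-\varepsilon)\rho}+\ee^{(r_0-\rho-T)/2+3\varepsilon T}.
\end{equation}
\end{prop}

For $\Lambda\ge0$ write $\psi^\Lambda_{z,r}(W)=\psi_{z,r}(W)+\Lambda\dim W\,(N-\dim W)$.

\begin{lemma}\label{lem:submod}
There is a constant $C_0$ such that $\psi_{z,r}(W)$ is $C_0$-Lipschitz in $z$ and in $r$, and such that, for distinct rational $W,W'$ of the same dimension,
\begin{equation}\label{eq:submod}
\psi^\Lambda_{z,r}(W\cap W')+\psi^\Lambda_{z,r}(W+W')\le\psi^\Lambda_{z,r}(W)+\psi^\Lambda_{z,r}(W')+C_0-2\Lambda.
\end{equation}
\end{lemma}

\begin{proof}
Along a geodesic, $\|W\|^2$ is a positive combination of exponentials with bounded exponents. This gives the Lipschitz property. It also shows that the maximum on a ball is attained on the boundary circle. On that circle $\|W\|^2$ is a trigonometric polynomial of bounded degree in the angle. For two such polynomials we have $\|F\|_\infty\|G\|_\infty\ll\|FG\|_\infty$, by compactness. We combine this with the standard pointwise inequality
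\[
\|W\cap W'\|_{z'}\|W+W'\|_{z'}\le\|W\|_{z'}\|W'\|_{z'}.
\]
The terms involving $\Lambda$ contribute $-2\Lambda(\dim W-\dim(W\cap W'))^2\le-2\Lambda$.
\end{proof}

Assume the hypothesis of Proposition \ref{prop:nondiv}. Let $\rho_W(z)$ be the distance from $z$ to the set $\{z':\psi^\Lambda_{z',0}(W)\ge0\}$. This function is $1$-Lipschitz, and $\rho_W(z_0)\le r_0$. We have $\rho_W(z)>r$ if and only if $\psi^\Lambda_{z,r}(W)<0$.

Given an integer $q\ge2$, the \emph{successors} of $z=t+\ii y$ are the points $z'=t+(a+\ii)y/q$ with $a=0,\dots,q-1$. They lie within distance $1+\log q$ of $z$. We write $\mathbb E_{z'}$ for the average over them.

\begin{lemma}\label{lem:contract}
For $\frac12<\theta<1$, uniformly in $W$, $z$, $q$ and $\Lambda$,
\[
\mathbb E_{z'}\,\ee^{\theta\rho_W(z')}\ll_\theta1+q^{\theta-1}\ee^{\theta\rho_W(z)}.
\]
\end{lemma}

\begin{proof}
We first show that, for $j\ge1$ and nonzero $w\in U_j\otimes\C$,
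\begin{equation}\label{eq:contract}
\mathbb E_{z'}\|w\|_{z'}^{-2\theta/j}\ll q^{\theta-1}\|w\|_z^{-2\theta/j}.
\end{equation}
We may assume $z=\ii$. Let $j=1$ and let $w=(w_1,w_2)$ be a unit vector. Then $\|w\|_{z'}^2=q^{-1}(|w_1|^2+|aw_1+qw_2|^2)$. If $|w_1|\le\frac12$ this is $\gg q$, and $q^{-\theta}\le q^{\theta-1}$. Otherwise it is $\gg q^{-1}(1+(a-a_0)^2)$ for some real $a_0$, and \eqref{eq:contract} follows because $2\theta>1$. For general $j$, factor $w=\ell_1\cdots\ell_j$ with $\ell_i\in\C^2$. We have $\|w\|_{z'}\asymp\prod_i\|\ell_i\|_{z'}$ uniformly, so H\"older's inequality reduces \eqref{eq:contract} to the case $j=1$.

Write the exterior product of a basis of $\Delta\cap W$ as $w_0+\sum_\nu w_\nu$. Here $w_0$ is invariant, and the $w_\nu\ne0$ lie in orthogonal irreducible summands isomorphic to $U_{j_\nu}$, $j_\nu\ge1$. Let $\kappa=\ee^{-2\Lambda\dim W(N-\dim W)}-\|w_0\|^2$. If $\kappa\le0$, then $\rho_W=0$ everywhere. If $\kappa>0$, then $\rho_W$ is the distance to the set where $\sum_\nu\|w_\nu\|^2\ge\kappa$. There is at least one $w_\nu$, since $\rho_W$ is finite.

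By irreducibility, the maximum of $\|w_\nu\|$ on $\mathcal B(z,r)$ is $\asymp\ee^{j_\nu r/2}\|w_\nu\|_z$. Hence
\[
\ee^{\theta\rho_W(z)}\asymp1+\min_\nu\big(\kappa^{-1/2}\|w_\nu\|_z\big)^{-2\theta/j_\nu}.
\]
Now apply \eqref{eq:contract} to the component that attains the minimum at $z$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:nondiv}]
We choose $q$ below. Put $b=2+2\log q$ and $\Lambda=C_0(b+1)$. Let $\rho^*(z)=\max_W\rho_W(z)$. The maximum exists because only finitely many $W$ have $\|W\|_z<1$.

Suppose that $r=\rho^*(z)-b>0$. We claim that the subspaces with $\rho_W(z)\ge r$ have distinct dimensions. Each of them has $\psi^\Lambda_{z,r}(W)\le0$. If two had the same dimension, \eqref{eq:submod} would give a subspace $W''$ with $\psi^\Lambda_{z,r}(W'')\le C_0/2-\Lambda$. Then $\psi^\Lambda_{z,r+b}(W'')<0$, so $\rho_{W''}(z)>\rho^*(z)$, which is absurd.

At any successor of $z$, the maximum defining $\rho^*$ is attained by one of these at most $N$ subspaces. Also $\ee^{\theta\rho^*(z)}\ge q$. For $q$ large in terms of $U$ and $\varepsilon$, Lemma \ref{lem:contract} therefore yields
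\begin{equation}\label{eq:super}
\mathbb E_{z'}\,\ee^{\theta\rho^*(z')}\le q^{\theta-1+\varepsilon/2}\ee^{\theta\rho^*(z)}\qquad\text{if }\rho^*(z)>b,\quad\theta\in\{\tfrac12+\varepsilon,\,1-\varepsilon\}.
\end{equation}

For $t$ uniform in $[1,2)$, the points $z_l=q^{-l}(\lfloor q^lt\rfloor+\ii)$ form a Markov chain. It starts at $z_0$ and moves at each step to a uniformly chosen successor. Let $l=\lceil T/\log q\rceil$ and $c=\ee^{-\Lambda N}$. If $t\in\mathcal A$, the line through $u$ shows that $\rho^*(z_l)\ge\rho-O(1)$.

Let $l_0\in[0,l]$ be least such that $\rho^*(z_i)>b$ for all $l_0\le i<l$. If $l_0\ge1$, then $\rho^*(z_{l_0})\le2b$. We iterate \eqref{eq:super} from time $l_0$ and apply Markov's inequality. With $\theta=1-\varepsilon$, each value $l_0\ge1$ contributes
\[
O\big(\ee^{-(1-\varepsilon)\rho}q^{-\varepsilon(l-l_0)/2}\big)
\]
to $\Leb(\mathcal A)$. With $\theta=\frac12+\varepsilon$, the value $l_0=0$ contributes
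\[
O\big(\ee^{(1/2+\varepsilon)(r_0-\rho)-(1/2-3\varepsilon/2)T}\big).
\]
Summing over $l_0$ and using $r_0\le T$ completes the proof.
\end{proof}

\section{Tail estimate for fixed $X$}\label{sec:tail}

Throughout this section $M\ge1$, $\tau\ge1/M$, and $z=t+\ii M^{-2}$ with $t\in[\tau,2\tau]$. We put
\[
A=\log(\tau M),\qquad B=\log M,\qquad T=A+B.
\]

\begin{theorem}\label{thm:tail}
Fix $K\ge1$ and $\varepsilon>0$. If $\min(A,B)\ge T/K$, then for all $R\ge1$,
\begin{equation}\label{eq:tail}
\tau^{-1}\Leb\{t\in[\tau,2\tau]:\alpha_X(t+\ii M^{-2})>R\}\ll_{X,K,\varepsilon}R^{-1.01+\varepsilon}.
\end{equation}
\end{theorem}

Expand $s^m$ in powers of $s-t$, and use \eqref{eq:action} together with $M^{-2}\le\tau$. This gives
\begin{equation}\label{eq:coord}
\big|v_\sigma\big(s^m(s-t)^r\big)\big|\ll\|vg_z\|\,\tau^mM^{j_\sigma-2r}\qquad(m+r\le j_\sigma).
\end{equation}
The same notation and estimate apply to $\wedge^n\R^{2n}$ in place of $V$.

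\begin{lemma}\label{lem:sup}
Let $R$ be sufficiently large in terms of $X$, and suppose that $\alpha_X(z)>R$. Then there is $v\in V_\Z$ with $\|vg_z\|\le R^{-k}$ whose component of weight zero does not vanish. Moreover $\log R\le T/\sqrt2+O(1)$.
\end{lemma}

\begin{proof}
Take $L$ from \eqref{eq:L}, and let $h_-\le h_+$ be the least and the greatest weight occurring in $L$. Since $L$ is integral, some coordinate of weight $2m-j_\sigma=h_-$ has $|L_{\sigma,m}|\gg1$. The lower weights vanish, so $L_{\sigma,m}=L_\sigma((s-t)^m)$. By \eqref{eq:coord}, $1\ll R^{-1}M^{-h_-}$.

Similarly, some coordinate of weight $h_+$ has $|L_{\sigma,m}|\gg1$, and then
\[
(-t)^{j_\sigma-m}L_{\sigma,m}=L_\sigma\big(s^m(s-t)^{j_\sigma-m}\big).
\]
This gives $1\ll R^{-1}(\tau M)^{h_+}$. For large $R$ we conclude that $h_-<0<h_+$. As $h_+-h_-$ divides $k$, some $k$-fold tensor product of the two extreme components has weight zero. Hence $v=L^{\otimes k}$ has the required properties.

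By \eqref{eq:coord}, the coordinates of $v$ of weight zero are $O(R^{-k}\ee^{j_\sigma T/2})$. For these coordinates $\omega_{\sigma,m}\ge j_\sigma^2$. Proposition \ref{prop:dioph}, applied to the component of weight zero, gives
\[
k\log R\le\max_j\big(\tfrac12jT-\eta j^2\big)+2k^2\eta+O(1)\le\frac{T^2}{16\eta}+2k^2\eta+O(1).
\]
Optimising in $\eta$ proves the last claim.
\end{proof}

The subspaces of $V$ of extreme weight are rational, and they would become too short in the deformed lattice. We remove them by keeping only an interval of weights. The next lemma chooses that interval.

\begin{lemma}\label{lem:window}
Let $k$ be sufficiently large in terms of $n$. Let $a,b\ge0$ satisfy $\min(a,b)\le1$ and $d:=a+b-1\ge\frac25$. There is an interval $\mathcal I\ni0$, equal to $\R$ if $\min(a,b)=1$, with the following property. Let $0\le j\le nk$ be an integer, and suppose that
\[
\mathcal M=\{m\in\Z:0\le m\le j,\ 2m-j\in\mathcal I\}
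\]
has $l+1$ elements. Then every subset $\mathcal S\subset\mathcal M$ with $q$ elements satisfies
\begin{equation}\label{eq:window}
\sum_{m\in\mathcal S}\Big(am+b(j-m)-\frac{m(j-m)}k\Big)-d\sum_{r=l-q+1}^lr\le0.485\,kq.
\end{equation}
\end{lemma}

\begin{proof}
By the symmetry $m\mapsto j-m$ we may assume $a\ge b$. If $b<1$, we take
\[
\mathcal I=[-k(a+b),\,ky],\qquad y=\max(0,3b-1)\le a+b.
\]
For $a\ge n$ we have $\mathcal M=\{0,\dots,l\}$, independently of $a$, and the left side of \eqref{eq:window} is non-increasing in $a$. We may therefore assume $a\le n$. We may also assume $j,q>0$.

Divide $j$ and $m$ by $k$, and let $m$ be real. Then $\mathcal M$ is replaced by an interval $\Sigma$, of length $J$ say, and the summand by the convex function
\[
F(m)=am+b(j-m)-m(j-m).
\]
Write $\overline F$ for the mean of $F$ on $\Sigma$. The mean of $F$ on a subset of relative measure $\vartheta$ is at most $(1-\vartheta)\max_\Sigma F+\vartheta\overline F$. Indeed, the extremal subset consists of two end intervals. It is obtained by cutting $\Sigma$ in two and contracting each piece towards its outer endpoint by the factor $\vartheta$, so the claim follows from convexity.

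Take $\vartheta=q/(l+1)$. Passing from sums to integrals moves each point by $O(1/k)$, and $F'=O_n(1)$. So the left side of \eqref{eq:window}, divided by $kq$, is at most
\[
(1-\vartheta)\big(\max\nolimits_\Sigma F-dJ\big)+\vartheta\big(\overline F-\tfrac12dJ\big)+O_n(1/k).
\]
It suffices to show that both brackets are at most $0.48$. The maximum of $F$ is attained at an endpoint.

\emph{Case 1: $b=1$ or $j\le y$.} Here $\Sigma=[0,j]$, and
\[
\max\nolimits_\Sigma F-dJ=(1-b)j\le\tfrac13,\qquad\overline F-\tfrac12dJ=\tfrac12j-\tfrac16j^2\le\tfrac38.
\]

\emph{Case 2: $b<1$ and $y\le j\le a+b$.} Here $\Sigma=[0,J]$ with $j=2J-y$, and $J\le\frac12(d+1+y)$. Direct calculation gives
\begin{align*}
F(J)-dJ&=(1+y)J-J^2-by\le\tfrac14(1+y)^2-by,\\
\overline F-\tfrac12dJ&=\tfrac12(1+2b+y)J-\tfrac23J^2-by\le\tfrac3{32}(1+2b+y)^2-by,\\
F(0)-dJ&=(2b-d)J-by.
\end{align*}
The last expression is nonpositive if $d\ge2b$. If $d<2b$ it is at most $\frac12(2b-d)(d+1+y)-by$.

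For $b\le\frac13$ we have $y=0$, and the three quantities are at most $\frac14$, $\frac{25}{96}$ and $\frac{25}{72}$. For $b>\frac13$ we have $y=3b-1$. The first two are then at most $b-\frac34b^2\le\frac13$ and $b-\frac{21}{32}b^2\le\frac8{21}$. For the third we may assume $d<2b<2$. Using $b\le\frac12(1+d)$ and $d\ge\frac25$, we bound it by
\[
b\big(1-\tfrac12d\big)-\tfrac12d^2\le\tfrac12+\tfrac14d-\tfrac34d^2\le0.48.
\]

\emph{Case 3: $b<1$ and $j>a+b$.} Here $h=2m-j$ ranges over $[-(a+b),y]$, independently of $j$. For fixed $h$, the function
\[
F=\tfrac12(a+b)j+\tfrac12(a-b)h-\tfrac14(j^2-h^2)
\]
decreases in $j\ge a+b$. This case therefore follows from Case 2 with $j=a+b$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:tail}]
We may assume that $R$ is large and that the set in \eqref{eq:tail} is nonempty. Put $\rho=1.01\log R$. Since $1.01/\sqrt2<5/7$, Lemma \ref{lem:sup} gives $T\ge\frac75\rho$. Define
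\[
\delta=\max\big(0,\min(A,B)-\rho\big),\quad a=\frac{A-\delta}\rho,\quad b=\frac{B-\delta}\rho,\quad r_0=(a+b-1)\rho=T-\rho-2\delta.
\]
The hypotheses of Lemma \ref{lem:window} hold. Let $\mathcal I$ be the interval it provides. If $\delta>0$, then $\mathcal I=\R$.

\medskip
\emph{Step 1: the deformed lattice.} For each $\sigma$, let $m_\sigma,\dots,m_\sigma+l_\sigma$ be the indices $m$ with $2m-j_\sigma\in\mathcal I$. We discard $\sigma$ if there are none. Put $U=\bigoplus_\sigma U_{l_\sigma}$, and define $\iota:V\to U$ by
\begin{equation}\label{eq:iota}
\iota(v)_\sigma(P)=\lambda_\sigma\,v_\sigma\big((s/\tau)^{m_\sigma}P(s/\tau)\big),\qquad
\lambda_\sigma=R^k\ee^{-\rho}M^{-j_\sigma}\ee^{(T-\rho)l_\sigma/2}.
\end{equation}
This map kills $V_h$ for $h\notin\mathcal I$, and it is an isomorphism on $V_{\mathcal I}=\bigoplus_{h\in\mathcal I}V_h$. Thus $\Delta=\iota(V_\Z)$ is a lattice. We identify its rational subspaces with those of $V_{\mathcal I}$. Only finitely many representations $U$ can occur, so the constants of Section \ref{sec:nondiv} are uniform.

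Suppose that $\alpha_X(z)>R$, and take $v$ from Lemma \ref{lem:sup}. Then $\iota(v)\ne0$, because $0\in\mathcal I$. By \eqref{eq:coord},
\[
\big|\iota(v)_\sigma\big((s-t/\tau)^r\big)\big|\ll\lambda_\sigma R^{-k}M^{j_\sigma}\ee^{-rT}.
\]
Since $z/\tau=t/\tau+\ii\ee^{-T}$, formula \eqref{eq:action} gives $\|\iota(v)_\sigma\|_{z/\tau}\ll\ee^{-\rho-\rho l_\sigma/2}$. Therefore
\begin{equation}\label{eq:short}
\|\iota(v)\|_{z'}\ll\ee^{-\rho}\qquad\text{for all }z'\in\mathcal B(z/\tau,\rho).
\end{equation}
In the next two steps we prove that
\begin{equation}\label{eq:stable}
\psi_{z_0,r_0}(W)\ge-O(1)\qquad\text{for every rational }W.
\end{equation}

\emph{Step 2: graded subspaces.} Let $W=\bigoplus_hW_h$ with $W_h\subset V_h$. Let $w_h$ be the exterior product of a basis of $W_h\cap V_\Z$, and put $w=\bigwedge_hw_h$. For a set $\mathcal S$ of pairs $(\sigma,m)$, write $w(\mathcal S)$ for the corresponding Pl\"ucker coordinate, and similarly for $w_h$.

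Take $\eta=\rho/(4k)$. To each set $\mathcal S_h$ of $\dim W_h$ pairs of weight $h$ attach the number
\begin{equation}\label{eq:score}
|w_h(\mathcal S_h)|\prod_{(\sigma,m)\in\mathcal S_h}\xi_\sigma\,\ee^{\eta(2k^2-\omega_{\sigma,m})}.
\end{equation}
The factors $\xi_\sigma$ serve to break ties. Given a constant $C_1$, we can choose them in a bounded range $[1,C_2]$ so that, for each $h$, the nonzero numbers \eqref{eq:score} differ pairwise by a factor at least $C_1$. Indeed, distinct sets $\mathcal S_h$ involve distinct sets of indices $\sigma$. A uniformly random choice of the $\log\xi_\sigma$ therefore works once $C_2$ is large in terms of $C_1$ and $\dim V$.

Let $\mathcal S_h$ maximise \eqref{eq:score}, let $\mathcal S=\bigcup_h\mathcal S_h$, and let $q_\sigma$ be the number of pairs in $\mathcal S$ with first entry $\sigma$. By Proposition \ref{prop:dioph} and Minkowski's first theorem, every sublattice of $V_\Z$ has covolume $\gg1$ in the coordinates $v_{\sigma,m}\ee^{\eta(2k^2-\omega_{\sigma,m})}$. So each maximum in \eqref{eq:score} is $\gg1$. With \eqref{eq:omega} this gives
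\begin{equation}\label{eq:wS}
\log|w(\mathcal S)|\ge\rho\sum_{(\sigma,m)\in\mathcal S}\Big(\frac{m(j_\sigma-m)}k-\frac k2\Big)-O(1).
\end{equation}

Let $\mathcal S'\ne\mathcal S$ have the same multiplicities $q_\sigma$, with $w(\mathcal S')\ne0$. As $W$ is graded, $\mathcal S'$ and $\mathcal S$ have the same number of pairs of each weight. Hence they have the same values of $\prod\xi_\sigma$, of $\sum\omega_{\sigma,m}$ and of $\sum m$. It follows that
\begin{equation}\label{eq:isolated}
|w(\mathcal S')|\le C_1^{-1}|w(\mathcal S)|.
\end{equation}

We now estimate the covolume at the point $z_1=1+\ii\ee^{-r_0}\in\mathcal B(z_0,r_0)$. By \eqref{eq:action} and \eqref{eq:iota}, the coordinates of $\iota(v)g_{z_1}$ are
\[
\lambda_\sigma\ee^{r_0(r-l_\sigma/2)}\sum_{i=0}^r(-1)^{r-i}\binom ri\tau^{-m_\sigma-i}\,v_{\sigma,m_\sigma+i},\qquad0\le r\le l_\sigma.
\]
For each $\sigma$ keep the $q_\sigma$ largest values of $r$. Take the determinant of these linear forms on a basis of $W\cap V_\Z$. It is $\ll\|W\|_{z_1}$.

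By the Cauchy--Binet formula, this determinant is a common scale factor times $\sum_{\mathcal S'}c(\mathcal S')w(\mathcal S')$. The sum is over the sets with multiplicities $q_\sigma$. Each $c(\mathcal S')$ is a bounded integer: up to sign, it is a product of minors of the matrices $\big(\binom ri\big)$ with rows $l_\sigma-q_\sigma<r\le l_\sigma$.

None of these minors vanishes. Otherwise there would be a nonzero polynomial of degree at most $l_\sigma$, divisible by $(s-1)^{l_\sigma-q_\sigma+1}$, with $q_\sigma$ zero coefficients. But the multiplicity of a nonzero root is always less than the number of nonzero terms.

By \eqref{eq:isolated}, the term $\mathcal S'=\mathcal S$ thus dominates the sum when $C_1$ is large. Hence
\[
\log\|W\|_{z_1}\ge\log|w(\mathcal S)|+\sum_{(\sigma,m)\in\mathcal S}\Big(\log\lambda_\sigma-\frac{r_0l_\sigma}2-m\log\tau\Big)+r_0\sum_\sigma\sum_{r=l_\sigma-q_\sigma+1}^{l_\sigma}r-O(1).
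\]
We have $T-\rho-r_0=2\delta$, and $l_\sigma=j_\sigma$ whenever $\delta>0$. Since $\log\tau=A-B$, it follows that
\[
\log\lambda_\sigma-\tfrac12r_0l_\sigma-m\log\tau=k\log R-\rho-\rho\big(am+b(j_\sigma-m)\big).
\]
Insert this and \eqref{eq:wS}, and apply \eqref{eq:window} to each $\sigma$. We obtain
\[
\log\|W\|_{z_1}\ge k\rho\dim W\Big(\frac1{1.01}-\frac1k-\frac12-0.485\Big)-O(1).
\]
The bracket is positive, which proves \eqref{eq:stable} for graded $W$.

\medskip
\emph{Step 3: general subspaces.} Let $\gamma$ act on $V_h$ as multiplication by $2^h$. On the summand $U_{l_\sigma}$ of $U$ it acts as $g_{\ii/4}$ times a scalar that is bounded above and below. Also $2^{nk}\gamma$ maps $\Delta$ into itself. With the Lipschitz property in Lemma \ref{lem:submod}, this gives
\[
\psi_{z_0,r_0}(W\gamma)\le\psi_{z_0,r_0}(W)+C_3
\]
for a uniform constant $C_3$.

Take $\Lambda=C_0+C_3$, and let $W$ minimise $\psi^\Lambda_{z_0,r_0}$ over all rational subspaces. If $W\gamma\ne W$, then \eqref{eq:submod} with $W'=W\gamma$ contradicts minimality. So $W$ is $\gamma$-invariant, which means that it is graded. By Step 2 the minimum is at least $-O(1)$. This proves \eqref{eq:stable}.

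\medskip
\emph{Step 4: conclusion.} By \eqref{eq:stable}, a bounded dilate of $\Delta$ satisfies the hypothesis of Proposition \ref{prop:nondiv}. By \eqref{eq:short}, for large $R$ the inequality $\alpha_X(z)>R$ implies $t/\tau\in\mathcal A$. The left side of \eqref{eq:tail} is therefore
\[
\ll\ee^{-(1-\varepsilon)\rho}+\ee^{-\rho-\delta+3\varepsilon T}.
\]
Finally, $\rho+\delta\ge\min(A,B)\ge T/K$. For small $\varepsilon$ the second term is thus at most $\ee^{-(1-3K\varepsilon)\rho}$. As $\varepsilon$ is arbitrary, the theorem follows.
\end{proof}

\section{Convergence of moments}\label{sec:moments}

The ranges of $\tau$ not covered by Theorem \ref{thm:tail} reduce to averages over all quadratic forms. By \cite[Theorem 3.2]{GMO}, for $0<\beta<2(n+1)$ the mean of $H^\beta$ at the points $Z+\ii M^{-2}I$, with $Z$ uniform in the torus $\Sym_n(\R)/\Sym_n(\Z)$, is bounded for $M\ge1$.

\begin{lemma}\label{lem:long}
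Let $X'\in\{X,X^{-1}\}$ and $0<\beta<2(n+1)$. There is $K_0=K_0(X)$ such that, for $M\ge1$ and every interval $I$ of length $|I|\ge\frac12M^{K_0}$,
\[
\frac1{|I|}\int_I\alpha_{X'}(t+\ii M^{-2})^{\beta/2}\dd t\ll1.
\]
\end{lemma}

\begin{proof}
Cut the torus into equal cubes of side $\asymp M^{-2}$. On each cube, the value of $H$ at $Z+\ii M^{-2}I$ varies by a bounded factor. It is therefore enough to show that $tX'$ lies in a given cube for a proportion $O(M^{-n(n+1)})$ of the $t\in I$.

Majorise the indicator of the cube by a product of Fej\'er kernels. This trigonometric polynomial has mean $O(M^{-n(n+1)})$ and frequencies of size $O(M^2)$, and the absolute values of its coefficients have sum $O(1)$. The entries of $X'$ are algebraic and linearly independent over $\Q$. By Liouville's inequality, each nonconstant character that occurs has integral $O(M^{K_1})$ along the orbit segment, for some $K_1=K_1(X)$. We take $K_0=K_1+n(n+1)$.
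\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:1}]
Replacing $X$ by $-X$ deals with negative $t$. Replacing $M$ by a bounded multiple changes $\alpha_X$ by a bounded factor. In view of \eqref{eq:theta}, part (i) thus follows from
\begin{equation}\label{eq:alphamoment}
\frac1\tau\int_\tau^{2\tau}\alpha_X(t+\ii M^{-2})^{\beta/2}\dd t\ll1\qquad(M\ge1,\ \tau\ge1/M).
\end{equation}
For $\tau\ge M^{K_0}$ this is Lemma \ref{lem:long}.

Next let $\tau^{-1}\ge(\tau M)^{K_0}$. Put $w=\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$ and $J=\varphi_I(w)\in\Sp(n,\Z)$. Then $J\varphi_X(g)J^{-1}=\varphi_{X^{-1}}(wgw^{-1})$, and so $\alpha_X(z)\asymp\alpha_{X^{-1}}(-1/z)$. For $z=t+\ii M^{-2}$, the point $-1/z$ is within bounded hyperbolic distance of $-1/t+\ii(\tau M)^{-2}$. After the substitution $t\mapsto-1/t$, the bound \eqref{eq:alphamoment} follows from Lemma \ref{lem:long} with $\tau M$ in place of $M$.

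In the remaining range $\min(A,B)\ge T/(K_0+2)$. Since $\beta/2<1.01$, we obtain \eqref{eq:alphamoment} by integrating \eqref{eq:tail} over $R$.

For (ii), the variables $M^{-n/2}|S_f(M,tX,\vo)|$ converge in distribution to the law with tail $\Psi_f$, by \cite[Theorem 1.3 (i)]{GMO}. Part (i) with a slightly larger exponent shows that their $\beta$th powers are uniformly integrable. The value at $\beta=2$ is computed in \cite[Theorem 1.1 (iii)]{GMO}.
\end{proof}

\section{Lattice point problems}\label{sec:lattice}

Let $n\ge3$, and let $f\in C_c^\infty(\R^n)$ be nonnegative and not identically zero. For $\xi\in\R$ and $\vp\in\Z^n$ put
\[
F(\xi)=\sum_{Q(\vm+\vx)\le\xi}f\big(M^{-1}(\vm+\vx)\big),\qquad
F_{\vp}(\xi)=\int_{Q(\vv)\le\xi}f(M^{-1}\vv)e(-\vp\trans\vv)\dd\vv.
\]
Let $S(t)=\int e(t\xi)\dd F(\xi)=S_f(M,2tX,\vx)$ and $I_{\vp}(t)=\int e(t\xi)\dd F_{\vp}(\xi)$. The Fresnel integral formula gives
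\begin{equation}\label{eq:fresnel}
I_{\vo}(t)\ll\min(M^n,|t|^{-n/2}).
\end{equation}
By Poisson summation and repeated integration by parts, there is $C=C(X,f)$ such that, for any fixed $K,P>0$,
\begin{equation}\label{eq:poisson}
S(t)=\sum_{\|\vp\|\le CK}e(\vp\trans\vx)I_{\vp}(t)+O_{K,P}(M^{-P})\qquad(|t|\le2K/M).
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:3}]
By linearity we may assume $f\ge0$, and it suffices to bound $F-F_{\vo}$ uniformly. We may also assume that $M$ is large. By \eqref{eq:poisson}, the ratio $\kappa=S(0)/I_{\vo}(0)$ is $1+O(M^{-P})$. By \eqref{eq:fresnel}, $F_{\vo}'\ll M^{n-2}$. Esseen's smoothing inequality \cite{Es} gives
\[
\sup_\xi|F(\xi)-\kappa F_{\vo}(\xi)|\ll\int_{|t|\le M^n}\frac{|S(t)-\kappa I_{\vo}(t)|}{|t|}\dd t+M^{-n}\sup F_{\vo}'.
\]
Take $K=1/(2C)$, so that only $\vp=\vo$ occurs in \eqref{eq:poisson}. For $|t|\le2K/M$ the numerator is then $O(\min(M^{n-P},M^{n+2}|t|))$, so this range contributes $O(1)$. The rest consists of $O(\log M)$ dyadic ranges. Each contributes $O(M^{n/2})$, by \eqref{eq:fresnel} and by \eqref{eq:main} with $\beta=1$.
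\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:2}]
Choose $f$ equal to $1$ on $\{Q\le9\}$, and put $G=F-F_{\vo}$. Then $E_X(r,\vx)=G(r^2)$ for $r\le3M$, so (i) follows from Theorem \ref{thm:3}.

Fix a large $K$, and define the trigonometric polynomial
\begin{equation}\label{eq:EK}
\mathcal E_K(r)=\frac1{\pi\sqrt{\det X}}\sum_{0<\|\vp\|\le CK}\frac{\cos(2\pi\vp\trans\vx)}{|\vp|_*^{(n+1)/2}}\cos\Big(2\pi r|\vp|_*-\frac{(n+1)\pi}4\Big).
\end{equation}
The entries of $X^{-1}$ are linearly independent over $\Q$, so $|\vp|_*=|\vp'|_*$ only for $\vp'=\pm\vp$. We claim that
\begin{equation}\label{eq:B2}
\limsup_{M\to\infty}\frac1M\int_M^{2M}\big|r^{-(n-1)/2}E_X(r,\vx)-\mathcal E_K(r)\big|^2\dd r\ll\frac1K.
\end{equation}

Let $\phi$ be an even Schwartz function whose Fourier transform equals $1$ on $[-1,1]$ and vanishes outside $[-2,2]$. Put $h=M/K$ and $\phi_h(\xi)=h^{-1}\phi(\xi/h)$. By Plancherel's theorem, \eqref{eq:fresnel}, and \eqref{eq:main} with $\beta=2$,
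\[
\int_\R|G-G*\phi_h|^2\dd\xi\ll\int_{|t|\ge K/M}\frac{|S(t)|^2+|I_{\vo}(t)|^2}{t^2}\dd t\ll\frac{M^{n+1}}K.
\]
In \eqref{eq:B2} we may therefore replace $E_X(r,\vx)$ by $(G*\phi_h)(r^2)$.

Put $G_K=\sum_{0<\|\vp\|\le CK}e(\vp\trans\vx)F_{\vp}$. By \eqref{eq:poisson}, the derivative of $(G-G_K)*\phi_h$ is $O(M^{-P})$. The function itself is $O(M^{-P})$ at $\xi=-M^2$, because $G-G_K$ vanishes for $\xi<0$. So we may also replace $G$ by $G_K$.

For fixed $\vp\ne\vo$ and $M/2\le r\le3M$, we have as $M\to\infty$
\begin{align*}
F_{\vp}(r^2)&=\frac{(r/|\vp|_*)^{n/2}}{\sqrt{\det X}}J_{n/2}(2\pi r|\vp|_*)\\
&=\frac{r^{(n-1)/2}}{\pi\sqrt{\det X}\,|\vp|_*^{(n+1)/2}}\Big(\cos\Big(2\pi r|\vp|_*-\frac{(n+1)\pi}4\Big)+o(1)\Big).
\end{align*}
Moreover $\sqrt{r^2-u}=r-u/(2r)+o(1)$ for $|u|\le M^{5/4}$. It follows that, uniformly on $[M,2M]$ and up to $o(1)$, the function $r^{-(n-1)/2}(G_K*\phi_h)(r^2)$ is the sum \eqref{eq:EK} with each term multiplied by $\widehat\phi(M|\vp|_*/(2Kr))$.

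This factor is a bounded smooth function of $r/M$, and it equals $1$ for $|\vp|_*\le K$. In the mean square, the cross terms between distinct frequencies tend to zero by the Riemann--Lebesgue lemma. The limiting mean square distance from $\mathcal E_K$ is thus
\[
\ll\sum_{|\vp|_*>K}|\vp|_*^{-n-1}\ll K^{-1}.
\]
This proves \eqref{eq:B2}.

Summing over dyadic intervals, we may replace $[M,2M]$ by $[1,M]$ in \eqref{eq:B2}. As $K\to\infty$, the mean square of $\mathcal E_K$ tends to the right side of \eqref{eq:variance}, which proves (ii). Each $\mathcal E_K$ has a limit law, by the Kronecker--Weyl theorem. Testing \eqref{eq:B2} against bounded Lipschitz functions shows that these laws converge as $K\to\infty$, and that $r^{-(n-1)/2}E_X(r,\vx)$ converges in distribution to their limit. This proves (iii).
\end{proof}

\end{document}
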